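# Near-Optimal Algorithm for the Survivable Network Design Problem with Parallel Edges and Large Requirements

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study the *Survivable Network Design Problem* in which an edge may be bought any number of times. Let $k$ be the smallest nonzero connectivity requirement; the requirements are otherwise arbitrary. We give a deterministic polynomial time algorithm whose cost is within a factor $1+O(\sqrt{\log k/k})$ of the cut LP. When the demand graph is connected, the factor is $1+O(\log k/k)$, which is optimal up to the logarithm unless P = NP. For every $k$ above an absolute constant this improves on Jain's factor of 2. Comparable guarantees, independent of the size of the graph, were known only for uniform requirements. With metric costs, our solution also meets any feasible degree upper bounds to within one.

# 1 Introduction

**The survivable network design problem.** An instance of the Survivable Network Design Problem (SNDP) consists of an undirected graph with nonnegative edge costs and an integer requirement $\rho(u,v)\ge 0$ for each pair of vertices. We must buy edges as cheaply as possible so that every pair $u,v$ is joined by $\rho(u,v)$ edge-disjoint paths. There are two standard versions. In one, each edge can be bought once. In the other, studied for example in [2, 8], parallel copies can be bought and each copy is paid for. We call the second version Multi-SNDP, and it is the subject of this paper. The pairs with $\rho(u,v)>0$ form the *demand graph*, their endpoints are the *terminals*, and $k$ denotes the smallest positive requirement.

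**The iterative rounding approach.** Jain [11] obtained a 2-approximation for both versions by repeatedly rounding up a variable of value at least $1/2$ in the cut LP. His method extends to degree bounds $b(v)$ [16, 17, 18]. In particular, Louis and Vishnoi [20] obtain cost factor 2 and degrees at most $2b(v)+2$. They point out that the cost factor cannot be lowered without improving on Jain's algorithm itself.

For *uniform* requirements, where all pairs require exactly $k$, the factor 2 is far from the truth. Pritchard [25] conjectured that $1+O(1/k)$ is achievable with parallel edges. Karlin, Klein, Oveis Gharan and Zhang [13] obtained $1+O(1/\sqrt k)$. Hershkowitz, Klein and Zenklusen [10] proved the conjecture, also for a subset of terminals, together with a matching hardness result. They round the LP at no extra cost while losing $O(1)$ connectivity. Kumar and Swamy [15] and Nutov and Cohen [23] sharpened the loss, and Kumar and Swamy ask whether similar guarantees hold for more general survivable network design. All of these arguments use the uniformity of the requirements. To our knowledge, 2 has remained the best ratio for general requirements, for every constant $k$.

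**Necessity of parallel edges?** With single copies, even the uniform problem is NP-hard to approximate within a fixed $1+\varepsilon$, for all $k\ge2$ [25]. Outside the spanning uniform case, giving up some connectivity does not bring the cost down to the LP value either.

To see this, take three terminals with pairwise requirement $k$, and $k$ disjoint triangles of unit-cost edges. Match the vertices of each triangle to the three terminals by free edges. Putting 1 on the free edges and $1/2$ on the triangles is feasible and costs $3k/2$. On the other hand, $j$ edges of a triangle touch at most $j+1$ of its vertices, and a triangle is useful to a terminal only if the matched vertex is touched. A subgraph of cost $C$ with pairwise connectivity $k-s$ therefore has $3(k-s)\le k+C$, that is, $C\ge 2k-3s$. Thus a gap of $4/3-o(1)$ survives any $o(k)$ loss of connectivity.

**Our result.** With parallel edges, the approximation ratio and the integrality gap tend to 1 as $k$ grows, whatever the other requirements are. We prove a ratio of $1+O(\sqrt{\log k/k})$ in general, and $1+O(\log k/k)$ when the demand graph is connected. The latter case includes rooted requirements and the classical requirements $\rho(u,v)=\min\{\rho_u,\rho_v\}$. It is tight up to the logarithm, since a ratio of $1+\varepsilon/k$ is NP-hard for some fixed $\varepsilon>0$ [10].

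Both ratios come from an additive bound that holds for every instance. If $\mathsf{lp}$ is the LP value and $\tau$ is the cost of a minimum spanning tree on the terminals, we find a solution of cost
$$\mathsf{lp}+O\big(\tau\log(2+\mathsf{lp}/\tau)\big).$$
For metric costs and $k\ge2$, the solution can also be made to have degrees at most $b(v)+1$. We do not improve the factor 2 for small $k$, or for the single-copy version.

**Overview and technique.** A vertex solution of the LP has at most two fractional edges per endpoint. So if we gather the ends of the fractional edges at fewer points and solve the LP again, many edges become integral. We gather ends by sliding them along a tree. Edges whose costs lie within a factor $K$ of each other need only $O(\log K)$ rounds of gathering. Done naively, however, each round costs several copies of the tree, and the number of cost scales grows with the graph.

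To avoid this, we coarsen the tree from one scale to the next, and charge the loss at each scale to the *decrease* in its cost. These decreases telescope. Where the tree branches or has a shortcut, the decrease pays for the naive method. The rest of the tree consists of long stretches, each of which is replaced by a single edge in the coarser tree.

Within a stretch we slide the two ends of an edge towards each other. This creates an error only on cuts that cross the stretch at least twice. We keep a *reserve* of $O(\log K)$ copies of the coarser tree and reroute it along the stretch. The rerouting strengthens exactly those cuts, and costs only the difference in length. It also leaves a reserve on the finer tree, so one reserve serves scale after scale.

When the demand graph is disconnected, the spanning tree may be too expensive. We then split the instance into parts with cheap trees. The tool is a way of removing a flow of value $\mu$ that lowers every local connectivity by at most $2\mu$.

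**Other related work.** Karger's randomized rounding [12] gives ratios near 1 in regimes where every cut has requirement much larger than $\log n$. For requirements in $\{0,1\}$, the factor 2 was recently broken in [1, 9]. Degree bounds under metric costs were handled by splitting-off in [3, 6], and we use the same method.

Several of our ingredients have precedents. Alternating grouping with LP solving is the idea of Karmarkar and Karp [14] for bin packing. Charging each scale to the shrinking of a tree is familiar from light spanners [4, 19]. Our flow removal statement is a fractional, all-pairs relative of theorems of Okamura [24] and Mader [22]. Paths that cross each set of a laminar family at most twice are also used in [26].

**Organization.** Section 2 gives the LP and the known results that we use. Section 3 presents the main theorem and the algorithm, and derives the theorem from two lemmas. These lemmas are proved in Sections 4 and 5.

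# 2 Preliminaries

For a vector $x$ indexed by edges, let $c(x)=\sum_e c(e)x_e$, and let $x(\delta(S))$ be its total value on the edges with exactly one end in $S$. For $x\ge0$, let $\lambda_x(u,v)$ be the value of a minimum $u$–$v$ cut. Put $R(S)=\max_{u\in S,\,v\notin S}\rho(u,v)$, with $R(\emptyset)=R(V)=0$. A vector is *feasible* if it satisfies the constraints of Figure 1. The solutions of Multi-SNDP are the feasible integral vectors. All vectors are rational, and requirements may be given in binary.

$$
\begin{aligned}
\mathsf{lp}\ \stackrel{\text{def}}{=}\quad\text{minimize}\quad & c(x)\\
\text{subject to}\quad & x(\delta(S))\ge R(S) &&\forall S\subseteq V,\\
& x_e\ge 0 &&\forall e .
\end{aligned}
$$

Figure 1: The LP for Multi-SNDP

We identify an edge, a tree or a walk with the vector that counts how often it uses each edge. Loops are ignored. We say that $x$ *dominates* $y$ if $x(\delta(S))\ge y(\delta(S))$ for all $S$. A walk dominates the edge joining its ends, so replacing an edge by such a walk preserves feasibility.

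**Fact 2.1** (Jain [11]).

(a) *Let $g\ge0$, and let $A$ be a multiset of edges whose ends lie in a set $U$. Suppose that the polytope $\{y\in[0,1]^A: g+\sum_{e\in A}y_e\,e\text{ is feasible}\}$ is nonempty. Then a vertex minimizing any linear function can be found in polynomial time, and every vertex has at most $2|U|$ fractional coordinates.*

(b) *If $z,r\ge0$, $z$ is integral and $z+r$ is feasible, then a feasible integral vector of cost at most $c(z)+2c(r)$ can be found in polynomial time.*

For (a), Jain's uncrossing gives a laminar family with as many sets as fractional edges, whose cuts are linearly independent on those edges. This uses the weak supermodularity of $R(S)-g(\delta(S))$, and not its integrality. The traces of these sets on $U$ are laminar, distinct and nonempty, so there are at most $2|U|$ of them. Part (b) is Jain's 2-approximation applied after buying $z+\lfloor r\rfloor$.

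Applying (b) to $x/\theta$, with requirements in $\{0,1\}$, gives the following.

**Fact 2.2.** *Given $x\ge0$, $\theta>0$ and a list of pairs with $\lambda_x(u,v)\ge\theta$, a forest of cost at most $2c(x)/\theta$ connecting each of these pairs can be found in polynomial time.*

**Fact 2.3** (Mader [21]; Frank [5] for the algorithm). *Let $v$ be a vertex of even degree in a multigraph, incident with no bridge. The edges at $v$ can be paired, and each pair $uv,vu'$ replaced by $uu'$, without changing the connectivity between any two other vertices. This takes polynomial time, even with multiplicities given in binary.*

This operation is called *splitting off* $v$. By scaling all entries to even integers, it applies to any vertex of any nonnegative rational vector.

We treat the components of the input graph separately and pass to the shortest path metric. An edge of the metric can be bought as a shortest path, so neither the LP value nor the optimum changes. Splitting off does not increase metric cost, so deleting the non-terminals does not change $\mathsf{lp}$ either, as observed in [8]. From now on the graph is complete, $c$ is a metric (zero distances are allowed), and the input consists of $n$ terminals. We write $\tau$ for the cost of their minimum spanning tree. Every distance is at most $\tau$.

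# 3 Main Theorem and the Algorithm

**Theorem 3.1** (Main Theorem). *For Multi-SNDP, solutions with the following costs can be found in deterministic polynomial time. All implied constants are absolute.*

1. *At most $\mathsf{lp}+O(\tau\log(2+\mathsf{lp}/\tau))$, for every instance.*
2. *At most $(1+O(\log k/k))\cdot\mathsf{lp}$, if $k\ge2$ and the demand graph is connected.*
3. *At most $(1+O(\sqrt{\log k/k}))\cdot\mathsf{lp}$, if $k\ge2$.*

If $\tau=0$ then every edge is free, so we assume $\tau>0$. The algorithm uses an integer $K\ge64$ and the quantities
$$H=K^4,\qquad \Gamma=62(\lfloor\log_2H\rfloor+1),\qquad D=4(\Gamma+30)=O(\log K).$$

Let $T$ be a tree on a subset of the points. We call $T$ *$\alpha$-fine* if each of its edges costs at most $\alpha$, and every point of the metric is within distance $\alpha$ of a vertex of $T$. A *reserve* on $T$ is a vector that takes a value in $[D,D+1)$ on every edge of $T$ and is zero elsewhere.

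The following lemma rounds one scale of edges.

**Lemma 3.2** (Main Lemma). *Let $T$ be $\alpha$-fine. Let $x$ have entries in $[0,1)$ and be supported on edges with costs in $(K\alpha,K^2\alpha]$. Both of the following can be done in time polynomial in $K$ and the input size.*

- ***Coarsening.** From $T$ and $x$, compute a $K^4\alpha$-fine tree $T'$ with $\Delta\stackrel{\text{def}}{=}c(T)-c(T')\ge0$.*
- ***Rounding.** Given any $g\ge0$ and any reserve $w'$ on this $T'$ such that $g+x+w'$ is feasible, compute an integral $z\ge0$, a vector $r\ge0$ and a reserve $w$ on $T$ such that $g+z+r+w$ is feasible and*
$$c(r)\le \frac6K\,c(x),\qquad c(z)+c(w)\le\Big(1+\frac4K\Big)c(x)+c(w')+O(D\Delta).$$

The algorithm is given in Figure 2. It builds trees from fine to coarse, and then rounds from coarse to fine.

---

**Input:** a feasible vector $x$ and an integer $K_0\ge2$.

1. Initialize as follows.

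   (a) Let $K:=\max\{64,\min\{K_0,n^2\}\}$, and let $L\ge1$ be the least integer with $K^{4L}\ge n^2$.

   (b) Round $x$ up on all edges of cost at most $\tau/n^2$. Let $z:=\lfloor x\rfloor$ and $r:=0$.

   (c) For $0\le j<4L$, let $\alpha_j:=K^{j-1}\tau/n^2$. Let $x^j$ be the restriction of $x-\lfloor x\rfloor$ to the edges with costs in $(K\alpha_j,K^2\alpha_j]$.

   (d) Subdivide a minimum spanning tree by new points into edges of cost at most $\alpha_0$, and call the result $T_0$. Extend the metric to the new points by shortest paths.

2. For $a=0,1,2,3$ do

   (a) For $i=0,\dots,L-1$, coarsen $T_i$, using $x^{a+4i}$ and $\alpha_{a+4i}$, to obtain $T_{i+1}$.

   (b) Let $w:=D\cdot T_L$.

   (c) For $i=L-1,\dots,0$, round $x^{a+4i}$ using the reserve $w$ on $T_{i+1}$. Here $g$ is the sum of $z$, $r$ and the other unrounded vectors $x^j$. Add the first two outputs to $z$ and $r$, and let $w$ be the new reserve on $T_i$.

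   (d) Let $z:=z+\lceil w\rceil$ and $w:=0$.

3. Apply Fact 2.1(b) to $z+r$, and remove the new points.

Figure 2: A multiscale rounding algorithm for Multi-SNDP

---

For disconnected demand graphs we need a second lemma. It is used only in the analysis.

**Lemma 3.3** (Decoupling Lemma). *For every $x\ge0$ and $\theta>0$, there is a vector $x'\ge0$ such that*

- *$c(x')\le c(x)$,*
- *$\lambda_{x'}(u,v)\ge\lambda_x(u,v)-4\theta$ for all $u\ne v$, and*
- *$\lambda_x(u,v)>\theta$ whenever $x'_{uv}>0$.*

We now derive the theorem from the two lemmas.

*Proof. (of Main Theorem)* We first show that the algorithm returns a solution of cost at most
$$c(x)+O\big(c(x)/K_0+\tau\log K_0\big).\tag{1}$$

*Feasibility.* The tree $T_0$ contains every point, so it is $\alpha_a$-fine for each $a$. By induction $T_i$ is $\alpha_{a+4i}$-fine, and Lemma 3.2 applies at each step. The sum of $z$, $r$, $w$ and the unrounded $x^j$ stays feasible throughout. Hence $z+r$ is feasible in Step 3.

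To remove the new points, route each bought edge along a shortest path in the graph formed by $T_0$ and the original edges. Then replace each subdivided path by its original edge, with multiplicity equal to the smallest multiplicity on the path. This neither raises the cost nor lowers the connectivity between terminals.

*Cost.* Step 1(b) costs at most $\tau$. In one pass of Step 2, part (b) costs at most $D\tau$ and part (d) at most $\tau$. The values $\Delta$ in part (c) sum to $c(T_0)-c(T_L)\le\tau$. Counting $r$ twice, the final cost is at most
$$c(x)+\frac{16}{K}\sum_jc(x^j)+O(D\tau).$$
We have $\sum_jc(x^j)\le\min\{c(x),n^2\tau\}$, $K\ge\min\{K_0,n^2\}$ and $D=O(\log K_0)$. This proves (1).

*Running time.* There are at most $Kn^2$ new points. We solve polynomially many LPs, all with $0/1$ constraint matrices. Each one multiplies the common denominator of the current vector by a subdeterminant, so all numbers have polynomial length.

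*Parts 1 and 2.* Let $x$ be an optimal LP solution. Taking $K_0=\lceil2+\mathsf{lp}/\tau\rceil$ in (1) gives Part 1. If the demand graph is connected, then $\tau\le2\,\mathsf{lp}/k$ by Fact 2.2, and $K_0=k$ gives Part 2.

*Part 3.* Let $\theta$ be a positive integer of order $\sqrt{k\log k}$. By Fact 2.2, compute a forest $F_0$ connecting the demand pairs and a forest $F_1$ connecting all pairs with $\lambda_x(u,v)>\theta$, where
$$c(F_0)\le2\,\mathsf{lp}/k,\qquad c(F_1)\le2\,\mathsf{lp}/\theta .$$
Let $V_1,V_2,\dots$ be the components of $F_0\cup F_1$. Every demand lies within one of them. Let $\mathsf{lp}_j$ and $\tau_j$ be the LP value and the spanning tree cost of the instance on $V_j$.

With $x'$ from Lemma 3.3, the vector $x'+4\theta F_0$ is feasible and has no edge between different components. Therefore
$$\sum_j\mathsf{lp}_j\le\Big(1+\frac{8\theta}k\Big)\mathsf{lp},\qquad\sum_j\tau_j\le\Big(\frac2k+\frac2\theta\Big)\mathsf{lp}.$$
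Solve the LP on each $V_j$ and round it with $K_0=k$. By (1), the total cost is at most
$$\Big(1+O\Big(\frac\theta k+\frac{\log k}{\theta}+\frac{\log k}{k}\Big)\Big)\mathsf{lp}=\big(1+O(\sqrt{\log k/k})\big)\,\mathsf{lp}.$$
□

# 4 Proof of Main Lemma

**Notation.** A walk is a sequence of *positions*, with consecutive positions joined by *steps*. Different positions may hold the same point, and different steps may use the same edge. A vector indexed by steps is also regarded as a vector on edges, by summing. For a multiset $M$ of non-loop edges with weights $x_e\in(0,1)$, write $x_M=\sum_{e\in M}x_e\,e$. We say that $M$ is *placed* on a collection of walks if each end of each edge is assigned a position holding that point, and at most $H$ positions are used on each walk.

The proof rests on three claims. The first builds the coarser tree, and the other two do the rounding.

**Claim 4.1.** *[Coarsening] Let $T$ be a tree with $c(T)\ge\eta>0$, and let $M$ be a weighted multiset of edges between vertices of $T$. Suppose that every edge of $T$ and of $M$ costs at most $\eta$. In polynomial time we can compute*

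- *a tree $T'$ on a subset of the vertices of $T$, with $\Delta=c(T)-c(T')\ge0$,*
- *a set $E^*$ of edges of $T'$, and for each $f\in E^*$ a walk $Q_f$ in $T$ joining the ends of $f$,*
- *further walks $B_1,\dots,B_p$ in $T$, and*
- *a partition of $M$ into $M_0$, $M_B$ and $(M_f)_{f\in E^*}$,*

*with the following properties.*

(a) *Each edge of $T'$ costs at most $15K\eta$. Each vertex of $T$ is within distance $16K\eta$ of a vertex of $T'$.*

(b) *Each walk costs at most $17K\eta$. The ends of the edges in $M_f$ lie on $Q_f$, and those of the edges in $M_B$ lie on $B_1\cup\dots\cup B_p$.*

(c) *$c(x_{M_0})\le c(x_M)/K$.*

(d) *The edges of $T$ that lie on no $Q_f$ have total cost $O(\Delta)$. Each of the following is also $O(\Delta)$:*
$$c(T')-c(E^*),\qquad\sum_{f\in E^*}\big(c(Q_f)-c(f)\big),\qquad p\eta+\sum_jc(B_j).$$

**Claim 4.2.** *[Several walks] Let $M$ be placed on $B_1,\dots,B_p$, with all its edges of cost at most $\eta$. If $g\ge0$ and $g+x_M$ is feasible, we can find an integral $z\ge0$ such that $g+z$ is feasible and*
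$$c(z)\le c(x_M)+3\Gamma\sum_jc(B_j)+30p\eta.$$

**Claim 4.3.** *[One walk] Let $M$ be placed on a single walk $Q$, let $f$ be the edge joining the ends of $Q$, and let $\mu\in[D,D+1)$. If $g\ge0$ and $g+x_M+\mu f$ is feasible, we can find an integral $z\ge0$ and a vector $w$ on the steps of $Q$, with all entries at least $D$, such that $g+z+w$ is feasible and*
$$c(z)+c(w)\le c(x_M)+\mu\,c(f)+2D\big(c(Q)-c(f)\big).$$

*Proof. (of Main Lemma)* Let $N$ be a maximal set of vertices of $T$ with pairwise distances greater than $\alpha$. Every point $u$ is within $2\alpha$ of some $\hat u\in N$. Replace each edge $e=uv$ in the support of $x$ by the walk $u,\hat u,\hat v,v$, with weight $x_e$. Put the two outer edges into $r$, and put the middle edge into $M$ unless it is a loop. Since $c(e)>K\alpha$,
$$c(r)\le\frac4K\,c(x),\qquad c(x_M)\le\Big(1+\frac4K\Big)c(x).$$

If $c(T)=0$, then $M$ is empty, and we take $T'=T$, $w=w'$ and $z=0$. Otherwise let $\eta=\min\{2K^2\alpha,c(T)\}$. All edges of $T$ and $M$ cost at most $\eta$, so Claim 4.1 applies. By (a), the tree $T'$ is $K^4\alpha$-fine, because $\alpha+32K^3\alpha\le K^4\alpha$. This completes the coarsening.

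By (b), each walk visits at most $34K^3+1\le H$ distinct points of $N$. Using first occurrences, we can therefore place $M_B$ on the walks $B_j$ and each $M_f$ on $Q_f$.

Start from the feasible vector $g+r+x_M+w'$ and perform the following steps. Whenever a claim is applied, the rest of the current vector plays the role of its $g$.

1. Move $x_{M_0}$ into $r$. By (c), we now have $c(r)\le6c(x)/K$.
2. Apply Claim 4.2 to $M_B$.
3. For each $f\in E^*$ in turn, apply Claim 4.3 to $M_f$ and $Q_f$, with $\mu=w'_f$.
4. Round $w'$ up on the edges of $T'$ outside $E^*$.
5. Add $D$ copies of each edge of $T$ that lies on no $Q_f$.

Each step preserves feasibility. By (d), Steps 2–5 together increase the cost by $O(D\Delta)$. Apart from $g+r$, we are left with an integral vector and a vector on $T$ whose entries are all at least $D$. Moving integer amounts from the latter to the former turns it into a reserve. □

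It remains to prove the three claims.

*Proof. (of Claim 4.1)* Write $d_T$ for distance along $T$. We modify $T$ in three stages, which lower its cost by $\Delta_1$, $\Delta_2$ and $\Delta_3$.

**Pruning.** Root $T$ at any vertex. Let $T_1$ be the subtree formed by the root and all vertices that have a descendant at $d_T$-distance at least $\eta$. For a vertex $v$ of $T$, let $\pi(v)$ be its lowest ancestor in $T_1$, possibly $v$ itself. Then $d_T(v,\pi(v))<2\eta$. For $u\in T_1$, call the subtree on $\pi^{-1}(u)$ the *pendant tree* at $u$. The pendant trees have total cost $\Delta_1=c(T)-c(T_1)$.

A vertex of $T_1$ with no child in $T_1$ has a pendant tree of cost at least $\eta$. (For the root this uses $c(T)\ge\eta$.) Let $Z$ consist of the root and all vertices of $T_1$ that do not have exactly one child in $T_1$. Then $|Z|\le2\Delta_1/\eta$. The set $Z$ cuts $T_1$ into $|Z|-1$ paths, which we call *segments*. As $Z$ grows below, the segments are subdivided accordingly.

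**Taking shortcuts.** We maintain a tree $T_2$, initially $T_1$, with the following invariant. It contains $Z$, and it consists of some segments, called *live*, and of extra edges with both ends in $Z$. Every other segment is *dead* and costs at most $14\eta$.

Suppose that some $uv\in M$, with its ends taken in either order, satisfies
$$d_T(\pi(u),Z)>14\eta\qquad\text{and}\qquad d_T(\pi(u),\pi(v))>14\eta.\tag{2}$$
Then $u_1=\pi(u)$ is interior to a live segment. Follow this segment from $u_1$ in each direction until the distance first reaches $13\eta$. This gives two *arms*, each of cost in $[13\eta,14\eta)$. They contain neither $\pi(v)$ nor a vertex of $Z$.

Let $v_1=\pi(v)$ if this vertex is in $T_2$. Otherwise let $v_1$ be the nearer end of the dead segment containing $\pi(v)$. In both cases $v_1$ lies in $T_2$ and on neither arm, and
$$c(u_1v_1)\le2\eta+\eta+2\eta+7\eta=12\eta.$$
All vertices of the arms have degree two in $T_2$. So the path from $u_1$ to $v_1$ in $T_2$ contains a whole arm. Delete the edges and interior vertices of that arm, add the edge $u_1v_1$, and add $v_1$ and both ends of the arm to $Z$. The invariant is preserved, and $c(T_2)$ drops by at least $\eta$.

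Repeat until (2) never holds. Each repetition enlarges $Z$, so there are polynomially many. With $\Delta_2=c(T_1)-c(T_2)$, their number is also at most $\Delta_2/\eta$. Hence the extra edges cost at most $12\Delta_2$, the dead segments cost at most $14\Delta_2$, and
$$\eta|Z|\le2\Delta_1+3\Delta_2.\tag{3}$$

Call $uv\in M$ *near* if $\pi(u)$ or $\pi(v)$ is within $d_T$-distance $14\eta$ of $Z$. Since (2) fails, both are then within $28\eta$ of $Z$. If $uv$ is not near, then $d_T(\pi(u),\pi(v))\le14\eta$, and both projections are interior to the same live segment.

**Straightening.** On each live segment, measure distance from one fixed end. Given $j\in\{0,\dots,K-1\}$, for every integer $i\ge0$ with $i\equiv j\pmod K$, mark the first vertex at distance at least $14\eta i$, if there is one. The marked vertices cut the live segments into *stretches*, each of cost at most $14K\eta+\eta\le15K\eta$.

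An edge $uv$ that is not near is *split* if a marked vertex lies strictly between $\pi(u)$ and $\pi(v)$. This forces $14\eta i$ into a half-open interval of length at most $14\eta$ determined by the edge. So each edge is split for at most one value of $j$. Choose the $j$ that minimizes the weighted cost of the split edges, and let $M_0$ consist of them. This gives (c). Assign every edge that is neither near nor split to a stretch containing both its projections.

Obtain $T'$ from $T_2$ by replacing each stretch with the edge joining its ends. Put $\Delta_3=c(T_2)-c(T')\ge0$, so that $\Delta=\Delta_1+\Delta_2+\Delta_3$. Every vertex of $T$ is within $2\eta+7\eta+15K\eta\le16K\eta$ of a vertex of $T'$, and (a) follows.

**The walks.** For a stretch $P$, let $\omega(P)$ be the cost of the pendant trees at its vertices outside $Z$. Each such vertex lies on at most two stretches, so $\sum_P\omega(P)\le2\Delta_1$. Let $Q_P$ be the walk between the ends of $P$ that traverses $P$ once and these pendant trees twice. It costs $c(P)+2\omega(P)$, and it visits the ends of all edges assigned to $P$.

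Call $P$ *heavy* if $\omega(P)>K\eta$. A heavy stretch has $c(P)\le15\,\omega(P)$, so the heavy stretches cost at most $30\Delta_1$ in total.

For each stretch $P$ that is not heavy, put the edge $f$ that replaced it into $E^*$, let $Q_f=Q_P$, and let $M_f$ be the edges assigned to $P$. Then $c(Q_f)\le17K\eta$, and
$$\sum_{f\in E^*}\big(c(Q_f)-c(f)\big)\le\Delta_3+4\Delta_1,\qquad c(T')-c(E^*)\le12\Delta_2+30\Delta_1.$$
An edge of $T$ on no $Q_f$ lies in a pendant tree, a dead segment or a heavy stretch. Such edges cost at most $31\Delta_1+14\Delta_2$ in total.

Finally, let $M_B$ consist of the near edges and the edges assigned to heavy stretches. Let $F$ be the subforest of $T$ induced by the vertices $v$ with $d_T(\pi(v),Z)\le28\eta$. It contains the ends of all near edges, and each of its components meets $Z$. It contains edges of total cost at most $57\eta$ from each segment. So $c(F)\le\Delta_1+57\eta|Z|$, which is $O(\Delta)$ by (3).

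Take a closed walk traversing each component of $F$ twice, together with the walks $Q_P$ of the heavy stretches. These are $O(\Delta/\eta)$ walks of total cost $O(\Delta)$. Cut each into consecutive subwalks of cost less than $2\eta$, all but the last of cost at least $\eta$. The resulting walks $B_1,\dots,B_p$ satisfy (b) and (d). □

Claims 4.2 and 4.3 share a grouping procedure. Let $M$ be placed on $p$ walks. Call one end of each edge *left* and the other *right*, with the left end first if both are on the same walk. We will move left ends forward and right ends backward along their walks. The two ends of an edge never pass each other.

Let $W_e$ be the set of steps traversed by the ends of $e$, and let $\tilde e$ be the edge joining their current positions. For a step $t$, let $\nu(t)=|\{e:t\in W_e\}|$.

**Claim 4.4.** *[Grouping] If $g\ge0$ and $g+x_M$ is feasible, then in polynomial time we can move the ends, and find $y\in[0,1]^M$ and a vector $s\ge0$ on the steps, so that*

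(i) *$g+s+\sum_ey_e\,\tilde e$ is feasible;*

(ii) *$c(s)+\sum_ey_e\big(c(e)-c(W_e)\big)\le c(x_M)$;*

(iii) *$s(t)\le\nu(t)\le\Gamma$ for every step $t$;*

(iv) *at most $30p$ entries of $y$ are fractional.*

*Proof.* Start with $y_e=x_e$ and $s=0$. Whenever an end of $e$ moves across a step $t$, add $y_e$ to $s(t)$. The new $\tilde e$ together with $t$ dominates the old $\tilde e$, so (i) is preserved. The left side of (ii) does not change, and $s(t)\le\nu(t)$ still holds.

If the ends of $e$ reach the same position, stop moving them and set $y_e=1$. This preserves (i) because $\tilde e$ is a loop, and (ii) because now $c(e)\le c(W_e)$.

An edge is *active* until its value becomes integral or it is frozen by Rule 1 below. Each walk has two *lists*: the left ends of active edges on it, and the right ends of active edges on it. For a list $\Lambda$, let $h(\Lambda)$ be the number of distinct positions that it occupies. While there is an active edge, apply the first applicable rule.

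1. If a nonempty list has fewer than 16 ends, freeze the corresponding edges at their current values.
2. If a list has $|\Lambda|<8h(\Lambda)$, sort it by position and divide it into consecutive groups of 16 to 31 ends. Move the ends in each group to the last position of the group if they are left ends, and to its first position if they are right ends.
3. Otherwise, use Fact 2.1(a) to minimize the left side of (ii), subject to (i), over the values of the active edges.

Suppose that Rule 3 is applied with $m$ active edges. Their $2m$ ends occupy at most $m/4$ positions, so at most $m/2$ edges remain active afterwards.

Lists never gain ends. Hence Rule 1 is applied at most once to each of the $2p$ lists, which gives (iv).

The number $h(\Lambda)$ starts at most $H$ and never increases. Rule 2 lowers it to at most $|\Lambda|/16$, which is less than half its previous value. So Rule 2 is applied at most $\lfloor\log_2H\rfloor+1$ times to each list. In one application, different groups span disjoint sets of steps, so at most 31 ends cross any step. Each walk has two lists, which gives (iii). These bounds also show that the procedure takes polynomial time. □

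*Proof. (of Claim 4.2)* Apply Claim 4.4 and set
$$z=\sum_e\lceil y_e\rceil\,e+2\Gamma\sum_jB_j.$$
Since $e+W_e$ dominates $\tilde e$, property (iii) shows that $z$ dominates $s+\sum_ey_e\tilde e$. So $g+z$ is feasible. By (ii) and (iii), $\sum_ey_ec(e)\le c(x_M)+\Gamma\sum_jc(B_j)$. By (iv), rounding up the $y_e$ costs at most $30p\eta$. □

*Proof. (of Claim 4.3)* Apply Claim 4.4 with $g+\mu f$ in place of $g$. For each of the at most 30 fractional edges, move its left end to its right end, updating $s$ as before, and set $y_e=1$. Now $y$ is integral, (i) and (ii) still hold, and $\nu(t)\le\Gamma'$ for all $t$, where $\Gamma'=\Gamma+30=D/4$.

Let $I=\{e:y_e=1\}$. Let $P_e\supseteq W_e$ be the interval of steps between the original positions of the ends of $e$. Consider the signed vector on steps
$$w_0=s-\sum_{e\in I}W_e,$$
whose entries are at least $-\Gamma'$. Choose an inclusion-minimal $J\subseteq I$ such that $w_0+\sum_{e\in J}P_e\ge0$ on every step. Such a set exists because $J=I$ satisfies the inequality. Define
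$$z=\sum_{e\in I\setminus J}e,\qquad w=w_0+\sum_{e\in J}P_e+\mu Q.$$
Every entry of $w$ is at least $\mu\ge D$.

*Cost.* No step $t$ lies in more than $2\Gamma'$ of the intervals $P_e$ with $e\in J$. Indeed, if it did, select among these intervals the $\Gamma'$ that reach farthest left and the $\Gamma'$ that reach farthest right. Every step of an unselected interval through $t$ lies in at least $\Gamma'$ selected ones. So that interval could be removed from $J$, contradicting minimality.

By interval colouring, $J$ splits into at most $2\Gamma'$ classes of step-disjoint intervals. For one class, replacing each $P_e$ in $Q$ by $e$ leaves a walk between the ends of $f$. So the values $c(P_e)-c(e)$ in that class sum to at most $c(Q)-c(f)$. Using (ii),
$$
\begin{aligned}
c(z)+c(w)&=c(s)+\sum_{e\in I}\big(c(e)-c(W_e)\big)+\sum_{e\in J}\big(c(P_e)-c(e)\big)+\mu\,c(Q)\\
&\le c(x_M)+\mu\,c(f)+(2\Gamma'+\mu)\big(c(Q)-c(f)\big).
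\end{aligned}
$$
Since $2\Gamma'+\mu\le2D$, this is the required bound.

*Feasibility.* By (i), it suffices to show that the following vector is nonnegative on every cut:
$$z+w-\Big(s+\sum_{e\in I}\tilde e+\mu f\Big)=\sum_{e\in I}(e-\tilde e-W_e)+\sum_{e\in J}(P_e-e)+\mu(Q-f).$$
Fix a cut, and let $j$ be the number of steps of $Q$ that cross it. The last two terms on the right are nonnegative on the cut, because a walk dominates the edge joining its ends. There are three cases.

- If $j=0$, every term vanishes.
- If $j=1$, let $t$ be the crossing step. Then $e$ crosses the cut exactly when $t\in P_e$, and $\tilde e$ crosses it exactly when $t\in P_e\setminus W_e$. So the first sum vanishes.
- If $j\ge2$, use that $e+W_e$ dominates $\tilde e$. It follows that $e-\tilde e-W_e$ dominates $-2W_e$, so the first sum is at least $-2\Gamma'j$. The last term is at least $D(j-1)\ge2\Gamma'j$.

In each case the total is nonnegative. □

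# 5 Proof of Decoupling Lemma

By a *flow* of value $\mu$ we mean a nonnegative combination of simple paths between two given vertices, with coefficients summing to $\mu$.

**Claim 5.1.** *[Flow removal] Let $x\ge0$ be a vector on the edges of a multigraph, let $u\ne o$ be vertices, and let $\mu=\lambda_x(u,o)$. There is a $u$–$o$ flow $\varphi\le x$ of value $\mu$ such that $\lambda_{x-\varphi}(a,b)\ge\lambda_x(a,b)-2\mu$ for all $a\ne b$.*

*Proof. (of Decoupling Lemma)* We use induction on $|V|$. If every nontrivial cut has value greater than $2\theta$, take $x'=x$. Otherwise let $C\subsetneq V$ be an inclusion-minimal nonempty set with $\mu\stackrel{\text{def}}{=}x(\delta(C))\le2\theta$.

For any partition of $C$ into nonempty sets $C_1$ and $C_2$, the weight between them is
$$\tfrac12\big(x(\delta(C_1))+x(\delta(C_2))-\mu\big)>\theta.$$
Thus $\lambda_x(a,b)>\theta$ for all distinct $a,b\in C$.

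Contract $V\setminus C$ to a vertex $o$, keeping the edges distinct, and pick any $u\in C$. By the minimality of $C$, the $u$–$o$ connectivity is $\mu$. Let $\varphi$ be the flow from Claim 5.1. It saturates every edge at $o$. Let $x_{\rm in}$ be what remains on the edges inside $C$. Contraction does not lower connectivity, so
$$\lambda_{x_{\rm in}}(a,b)\ge\lambda_x(a,b)-4\theta\qquad\text{for distinct }a,b\in C.$$

Next define $x_{\rm out}$ on $(V\setminus C)\cup\{u\}$. It agrees with $x$ inside $V\setminus C$. Each path of $\varphi$ ends, before the contraction, at some $v\notin C$, and it contributes its coefficient to the edge $uv$. By the triangle inequality, $c(x_{\rm in})+c(x_{\rm out})\le c(x)$.

The vector $x_{\rm out}$ is dominated by $x$. It is also a copy of $x$ with $C$ contracted to $u$. These two facts show that $\lambda_{x_{\rm out}}=\lambda_x$ on pairs in $V\setminus C$. Split off $u$, apply the induction hypothesis on $V\setminus C$, and add $x_{\rm in}$ to the result.

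This gives the required $x'$. The conditions on cost and support, and on pairs within $C$ or within $V\setminus C$, follow from the above and from induction. A pair separated by $C$ has $\lambda_x\le2\theta$, so nothing is required of it. □

*Proof. (of Claim 5.1)* Put $\beta_{ab}=1$ if $\{a,b\}=\{u,o\}$, and $\beta_{ab}=2$ otherwise. Choose a $u$–$o$ flow $\varphi\le x$ of the largest value $\gamma$ such that
$$\lambda_{x-\varphi}(a,b)\ge\lambda_x(a,b)-\beta_{ab}\gamma\qquad\text{for all }a\ne b.$$
This is a feasible and bounded linear program in the path coefficients, so it has a rational optimum. We show that $\gamma=\mu$.

Suppose that $\gamma<\mu$. Then $u$ and $o$ lie in the same component $G'$ of the support of $x-\varphi$. We work in $G'$, with capacities $x-\varphi$. A *labelled cut* $(S,ab)$ consists of a pair $a,b$ and a minimum $a$–$b$ cut $S$.

If some unit $u$–$o$ flow $\psi$ in $G'$ had $\psi(\delta(S))\le\beta_{ab}$ for every labelled cut, then $\varphi+\varepsilon\psi$ would contradict the choice of $\gamma$, for small $\varepsilon>0$. So, by the minimax theorem, there is a probability distribution $y$ on labelled cuts such that every $u$–$o$ path $P$ in $G'$ satisfies
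$$\sum_{(S,ab)}y_{S,ab}\big(|P\cap\delta(S)|-\beta_{ab}\big)>0.\tag{4}$$

**Uncrossing.** Condition (4) depends only on the total weight of each label and the total weight of the cuts containing each edge of $G'$. Among the distributions with these totals, choose one minimizing $\sum y_{S,ab}|S||\bar S|$. We show that no two cuts in its support cross.

Suppose that $(S,ab)$ and $(S',a'b')$ cross, that is, the four *corners* $S\cap S'$, $S\setminus S'$, $\overline{S\cup S'}$ and $S'\setminus S$ are nonempty. Two corners are *opposite* if both cuts separate them. If $X,Y$ are opposite, and $E'$ is the set of edges between the other two corners, then as vectors
$$\delta(S)+\delta(S')=\delta(X)+\delta(Y)+2E'.\tag{5}$$
The same identity in a complete graph gives $|X||\bar X|+|Y||\bar Y|<|S||\bar S|+|S'||\bar S'|$. There are two cases.

1. A corner $X$ containing $a$ or $b$ is opposite to a corner $Y$ containing $a'$ or $b'$. Then $X$ separates $a,b$ and $Y$ separates $a',b'$. By (5), both are minimum cuts for these pairs, and $E'$ is empty. Move a small weight $\varepsilon$ from $(S,ab)$ to $(X,ab)$, and from $(S',a'b')$ to $(Y,a'b')$.

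2. There are no such corners. If $a,b$ were on the same side of $S'$, they would occupy both corners of that side. One of $a',b'$ lies on the other side, so we would be in Case 1. Hence $S'$ separates $a,b$, and likewise $S$ separates $a',b'$. The two cuts therefore have equal value, and each pair occupies two opposite corners. By (5), the corners containing $a$ and $b$ are both minimum $a$–$b$ cuts, and their cut vectors sum to $\delta(S)+\delta(S')$. The same holds for $a',b'$. Remove weight $\varepsilon$ from each of the two labelled cuts, and give $\varepsilon/2$ to each of these four corners, with the corresponding label.

In both cases the totals are preserved and $\sum y_{S,ab}|S||\bar S|$ decreases, which is impossible.

**Finding a path.** Represent each cut in the support by its side that avoids $o$. These sets form a laminar family. Each induces a connected subgraph, since it is a side of a minimum $a$–$b$ cut in a connected graph with positive capacities. Working from the smallest sets outward, build a spanning tree of $G'$ that is connected inside every set.

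The $u$–$o$ path in this tree meets each set in a subpath, if at all. So it crosses each cut at most twice, and it crosses each cut separating $u$ from $o$ exactly once. This contradicts (4). □

**Possible improvements?** The logarithm in Theorem 3.1 comes only from the number of regroupings in Claim 4.4. We do not know whether cost $\mathsf{lp}+O(\tau)$ is always attainable. That would match the hardness bound of [10] for connected demand graphs. The square root in Part 3 comes from balancing the decoupling loss $\theta/k$ against the tree cost $1/\theta$, and we do not know whether it is necessary. For small $k$ the spanning tree can cost as much as the whole LP solution, and our additive bound then gives no improvement over 2.

**Extensions.** We first return to degree bounds. Let $\rho(v)=\max_u\rho(u,v)$. Any feasible degree bounds satisfy $b(v)\ge\rho(v)$, so the following violates them by at most one.

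**Corollary 5.2.** *If the input graph is complete, its costs are metric and $k\ge2$, then the guarantees of Theorem 3.1 can be achieved with every vertex $v$ having degree at most $\rho(v)+1$.*

*Proof.* Our solution uses only terminals. Process each terminal $v$ in turn. First delete all bridges, which are not needed since $k\ge2$. Create a twin $v'$ at distance zero from $v$. Join it to $v$ by $\rho(v)$ or $\rho(v)+1$ parallel edges, whichever makes the degree of $v$ even. Then $v'$ meets all the requirements of $v$. Split off $v$ by Fact 2.3, delete loops, and rename $v'$ as $v$. The solution remains feasible, and $v$ has degree at most $\rho(v)+1$. Neither the cost nor any other degree increases. □

Our second extension needs no assumption on $k$. It contrasts with the single-copy example in Section 1.

**Corollary 5.3.** *For every instance of Multi-SNDP and every $\varepsilon\in(0,1/2)$, we can find in polynomial time an integral $z\ge0$ with $c(z)\le\mathsf{lp}$ and*
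$$\lambda_z(u,v)\ge(1-\varepsilon)\rho(u,v)-O\big(\varepsilon^{-2}\log(1/\varepsilon)\big)\qquad\text{for all }u\ne v.$$

*Proof.* Choose $k_0=O(\varepsilon^{-2}\log(1/\varepsilon))$ so that the ratio in Part 3 is at most $1+\varepsilon$ whenever $k\ge k_0$. Replace each requirement by $\lfloor(1-\varepsilon)\rho(u,v)\rfloor$, or by zero if this number is below $k_0$. The new LP value is at most $(1-\varepsilon)\,\mathsf{lp}$. Now apply Part 3. □

# References

[1] A. Ahmadi, I. Gholami, M. Hajiaghayi, P. Jabbarzade and M. Mahdavi. Breaking a long-standing barrier: $2-\varepsilon$ approximation for Steiner forest. FOCS, 2025.

[2] A. Agrawal, P. Klein and R. Ravi. When trees collide: an approximation algorithm for the generalized Steiner problem on networks. *SIAM J. Comput.*, 1995.

[3] Y. H. Chan, W. S. Fung, L. C. Lau and C. K. Yung. Degree bounded network design with metric costs. *SIAM J. Comput.*, 2011.

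[4] S. Chechik and C. Wulff-Nilsen. Near-optimal light spanners. SODA, 2016.

[5] A. Frank. Augmenting graphs to meet edge-connectivity requirements. *SIAM J. Discrete Math.*, 1992. See also [7].

[6] T. Fukunaga and H. Nagamochi. Approximating minimum cost multigraphs of specified edge-connectivity under degree bounds. Technical Report 2005-010, Kyoto University, 2005.

[7] H. N. Gabow. Efficient splitting off algorithms for graphs. STOC, 1994.

[8] M. X. Goemans and D. J. Bertsimas. Survivable networks, linear programming relaxations and the parsimonious property. *Math. Programming*, 1993.

[9] A. Gupta and V. Traub. Steiner forest: a simplified better-than-2 approximation. Preprint, 2025.

[10] D. E. Hershkowitz, N. Klein and R. Zenklusen. Ghost value augmentation for $k$-edge-connectivity. STOC, 2024. arXiv:2311.09941.

[11] K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. *Combinatorica*, 2001.

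[12] D. R. Karger. Random sampling in cut, flow, and network design problems. *Math. Oper. Res.*, 1999.

[13] A. R. Karlin, N. Klein, S. Oveis Gharan and X. Zhang. An improved approximation algorithm for the minimum $k$-edge connected multi-subgraph problem. STOC, 2022. arXiv:2101.05921.

[14] N. Karmarkar and R. M. Karp. An efficient approximation scheme for the one-dimensional bin-packing problem. FOCS, 1982.

[15] N. Kumar and C. Swamy. Almost tight additive guarantees for $k$-edge-connectivity. FOCS, 2025. arXiv:2506.20906.

[16] L. C. Lau, J. Naor, M. R. Salavatipour and M. Singh. Survivable network design with degree or order constraints. *SIAM J. Comput.*, 2009.

[17] L. C. Lau and M. Singh. Additive approximation for bounded degree survivable network design. STOC, 2008.

[18] L. C. Lau and H. Zhou. A unified algorithm for degree bounded survivable network design. *Math. Programming*, 2015.

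[19] H. Le and S. Solomon. A unified framework for light spanners. STOC, 2023.

[20] A. Louis and N. K. Vishnoi. Improved algorithm for degree bounded survivable network design problem. SWAT, 2010. arXiv:0911.4544.

[21] W. Mader. A reduction method for edge-connectivity in graphs. *Ann. Discrete Math.*, 1978.

[22] W. Mader. Paths in graphs, reducing the edge-connectivity only by two. *Graphs Combin.*, 1985.

[23] Z. Nutov and R. Cohen. Bicriteria approximation for $k$-edge-connectivity. ESA, 2025. arXiv:2507.03786.

[24] H. Okamura. Paths and edge-connectivity in graphs. *J. Combin. Theory Ser. B*, 1984.

[25] D. Pritchard. $k$-edge-connectivity: approximation and LP relaxation. WAOA, 2010. arXiv:1004.1917.

[26] O. Svensson, J. Tarnawski and L. A. Végh. A constant-factor approximation algorithm for the asymmetric traveling salesman problem. *J. ACM*, 2020.
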